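\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\inr}[2]{\langle #1,#2\rangle}
\newcommand{\hs}{\tfrac{\sqrt3}{2}}
\newcommand{\dg}{^{\circ}}

\title{Gaussian Isoperimetric Clusters May Have Disconnected Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the least-perimeter way to divide the Gaussian plane into cells of prescribed measure may require breaking a cell into pieces: there are $q\le 12$ positive measures for which every minimizing $q$-cluster has a disconnected cell. Thus the Gaussian analogue of Heppes' connectedness conjecture is false. These minimizers are not flat, which disproves a conjecture of Corneli et al.\ and answers a question of Milman and Neeman in the negative. It also follows that the multi-bubble isoperimetric profile of the Gaussian plane is not concave in general.

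The proof uses nine very small cells at different distances from the origin. Assuming that all cells are connected, a conservation law along the interfaces determines the large-scale shape of a minimizer. That shape contains two nearly parallel interfaces which eventually merge, and moving a piece of the smallest cell to the place where they merge saves perimeter.
\end{abstract}

\section{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, with density $\varphi$, and let $P(U)=\int_{\partial^*U}\varphi\,d\mathcal H^{n-1}$ be the Gaussian perimeter of a set $U$. A \emph{$q$-cluster} $\Omega=(\Omega_1,\dots,\Omega_q)$ is a partition of $\R^n$, up to a null set, into $q$ sets of finite Gaussian perimeter, called \emph{cells}. Its perimeter is $P(\Omega)=\frac12\sum_iP(\Omega_i)$ and its measure is the vector $\gamma(\Omega)=(\gamma(\Omega_i))_i$. The isoperimetric profile is the function
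\[
I_q(v):=\min\{P(\Omega):\gamma(\Omega)=v\}
\]
on the probability simplex in $\R^q$, and $\Omega$ is \emph{minimizing} if $P(\Omega)=I_q(\gamma(\Omega))$. The cells of a minimizing cluster have canonical open representatives, and connectedness always refers to these.

For $q\le n+1$ the problem was solved by Milman and Neeman \cite{MN}: the minimizers are the Voronoi partitions of $q$ equidistant points. Their main step was to show that in this range a stable cluster has flat interfaces and connected cells. They asked whether flatness persists for arbitrary $q$ \cite[Section 12.3]{MN}. A positive answer would give connectedness as well, and would confirm the following.

\begin{conjecture*}[{Corneli et al.\ \cite[Conjecture 2.1]{Corneli}}]
Every minimizing cluster in the Gaussian plane has flat interfaces.
\end{conjecture*}

Connectedness is the more basic issue. Splitting a cell creates additional boundary, and Heppes conjectured that it is never advantageous for soap bubbles in Euclidean space \cite[Problem 5]{SM}. Our main result is that for the Gaussian measure it can be.

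\begin{theorem}[Disconnected Cells]\label{thm:main}
Let $n=2$. There exist $q\le 12$ and $v_1,\dots,v_q>0$ with $\sum_iv_i=1$, such that every minimizing $q$-cluster of measure $v$ has a disconnected cell.
\end{theorem}

\begin{corollary}[Curved Interfaces]\label{cor:flat}
None of the minimizing clusters in Theorem \ref{thm:main} is flat. In particular, the conjecture above is false, and a stable regular cluster need not be flat.
\end{corollary}

Heppes also asked whether the Euclidean profile is concave \cite[Problem 4]{SM}. The Gaussian version fails too.

\begin{corollary}[Non-Concave Profile]\label{cor:concave}
Let $n=2$. For some $q\le13$ the profile $I_q$ is not concave.
\end{corollary}

These results concern the Gaussian plane. We do not settle Heppes' original Euclidean questions; see Section \ref{sec:conclude}.

\subsection{Previously Known and Related Results}

\begin{itemize}
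\item In Gaussian space, flatness, connectedness and concavity all hold for $q\le n+1$ \cite{MN}. Milman and Xu \cite{MX} proved that flat stationary regular partitions are stable for every $q$.
\item On $\R^n$ and $\mathbb S^n$, Milman and Neeman established connectedness \cite{MN2} and concavity \cite{MN3} for $q\le n+1$. Sullivan's multi-bubble conjecture has recently been proved for all $q\le n+2$ by Wang \cite{Wang}, by Lu--Wang--Xia--Zhang \cite{LWXZ} and by Xu \cite{Xu}. These proofs use that $q$ equidistant points fit in $\R^{n+1}$, and do not address larger $q$.
\item Disconnected cells are known to occur for densities which grow at infinity, as in the ``triple interval'' on the line with a log-convex density \cite{Bon}.
\end{itemize}
We are not aware of an earlier example of a minimizing cluster with a disconnected cell in Euclidean, spherical, hyperbolic or Gaussian space.

\subsection{Why a cell should split}

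The following picture is only motivation. Near a point at a large distance $r$ from the origin, and at scale $1/r$, the Gaussian density looks like $e^{-s}$, where $s$ is the radial coordinate. A small cell placed there costs perimeter \emph{in proportion} to its measure. A half-plane costs $r$ per unit of measure. A $120\dg$ sector with its apex on a radial interface costs only $\hs r\approx0.866\,r$, since it swallows the rest of that interface. Doubling the measure changes $r$ by only $O(1/r)$, so there is almost no economy of scale to hold a cell together.

Now suppose that two nearly parallel interfaces merge at distance $r_*$. Shortly before merging they run at distance $2\pi/(3r_*)$ from each other. A sector placed there swallows both, and costs only
\[
\frac{3-e^{-2\pi/(3\sqrt3)}}{2\sqrt3}\,r_*\approx0.780\,r_* .
\]
This price is available only to a set of the right size. A cell whose measure corresponds to the distance $0.95\,r_*$ is too large for it, and pays $0.866\cdot0.95\,r_*\approx0.823\,r_*$. It therefore gains by sending a small piece of itself to the merging point. The difficulty is to show that such a configuration occurs in a \emph{global} minimizer.

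\subsection{Ingredients of Proof}

\begin{itemize}
\item We replace the measure constraint by a convex penalty. This bounds the pressures of the small cells a priori, and allows local modifications without restoring measures.
\item The curvature of an interface is a constant multiple of $e^{|x|^2/2}$. This first integral is well known for self-shrinkers and $\lambda$-curves \cite{AL,Chang}. The constants satisfy Kirchhoff's law at the vertices, which forces tree-like parts of the network to be almost straight.
\item If the cells are connected, the network has boundedly many edges. After rescaling it converges to a diagram of straight segments, which we determine by sweeping outward from the origin. Each small cell is born on the cheapest available interface.
\item We follow this greedy rule for nine steps. After the eighth, two interfaces converge at a small angle, and the ninth cell is the one which profits from them.
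\end{itemize}

Section \ref{sec:plane} collects the properties of planar minimizers that we use. Section \ref{sec:penal} introduces the penalized problem, and Section \ref{sec:diagram} its limiting diagram. Section \ref{sec:events} shows how the diagram can change. Section \ref{sec:proof} proves the main results, and Section \ref{sec:conclude} lists open questions.

\section{Minimizing Clusters in the Plane}\label{sec:plane}

From now on $n=2$ and $\gamma^1:=\varphi\,\mathcal H^1$. We use the following known facts about a minimizing cluster; see \cite{Morgan} and \cite[Sections 4--6]{MN}.

\begin{enumerate}[(R1)]
\item The cells are open, and $\Sigma:=\bigcup_i\partial\Omega_i$ is a locally finite network of smooth curves, called \emph{edges}. Each edge separates two distinct cells. Edges end only at \emph{vertices}, where three of them meet at $120\dg$ angles.
\item There are numbers $p_i$, called \emph{pressures}, such that on an edge between $\Omega_i$ and $\Omega_j$,
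\begin{equation}\label{eq:EL}
\kappa=\inr{x}{\n}+p_i-p_j .
\end{equation}
Here $\n$ is the outer normal of $\Omega_i$, and the curvature $\kappa$ is positive where $\Omega_i$ is convex.
\item Let $X$ be a smooth compactly supported vector field and $f=\inr{X}{\n}$. The second derivative of $P-\sum_ip_i\gamma(\Omega_i)$ along the flow of $X$ is
\[
Q(X)=\int_\Sigma\big((f')^2-\kappa^2f^2-f^2\big)\,d\gamma^1+\text{vertex terms},
\]
where each edge ending at a vertex contributes at most $|X|^2|\kappa|\varphi$, evaluated there, in absolute value.
\end{enumerate}

\begin{lemma}\label{lem:finite}
If a minimizing cluster has at most $12$ cells, all connected, then its number of edges and vertices is bounded by an absolute constant $N$.
\end{lemma}
\begin{proof}
Three given cells share at most two vertices, since otherwise $K_{3,3}$ would embed in the plane. This bounds the number of vertices, and of edges having a vertex. An edge without vertices separates the plane, and its two cells lie entirely on opposite sides of it. These cells therefore share no other edge.
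\end{proof}

\begin{lemma}[Flux]\label{lem:flux}
The quantity $\Phi:=\kappa\,e^{-|x|^2/2}$ is constant on each edge. Orient the edge so that $\Omega_i$ is on its left. Then $\Phi$ defines a flow on the network which is conserved at every vertex.
\end{lemma}
\begin{proof}
Let $\tau$ be the unit tangent, so that $\n'=\kappa\tau$. Differentiating \eqref{eq:EL} gives $\kappa'=\kappa\inr{x}{\tau}$, so $\Phi$ is constant. It changes sign when $i$ and $j$ are exchanged. At a vertex of the cells $i,j,k$, sum \eqref{eq:EL} over $(i,j),(j,k),(k,i)$. The three normals sum to zero, hence so do the three curvatures.
\end{proof}

We call $\Phi$ the \emph{flux}. The next lemma says that an edge with a moderate pressure difference travels outward, and turns back at most once.

\begin{lemma}\label{lem:arc}
Consider an arc of an edge on which $|x|\ge15$ and $|p|\le0.91|x|$, where $p=p_i-p_j$.
\begin{enumerate}[(i)]
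\item The function $|x|$ has at most one critical point on the arc, and it is a strict maximum. We call it a \emph{top}.
\item We have $|\kappa|\le2|x|$. Where $|\kappa|\le|x|/100$, the arc makes an angle of at most $67\dg$ with the radial direction.
\item The length of the arc in $\{r\le|x|\le r'\}$ is at most $7(r'-r)+18/r$.
\item The polar angle has total variation at most $C(|p|+1)/r$ on the part of the arc in $\{|x|\ge r\}$, with $C$ absolute.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=\inr{x}{\n}$ and $h=|x|'$, so that $\kappa=u+p$ and $h^2=1-u^2/|x|^2$. Part (ii) follows, as $\arcsin0.92<67\dg$. If $|h|\le0.3$ then $|u|\ge0.95|x|$, and so
\[
h'=\frac{1-u(u+p)-h^2}{|x|}\le-\frac{|x|}{30}.
\]
Thus $h$ can cross $[-0.3,0.3]$ only once, and only downward. On the interval where it does so, $\int|x|\,ds\le18$. This proves (i) and (iii). That interval contributes at most $18/r^2$ to (iv). Elsewhere $|h|\ge0.3$, and the polar angle has speed $|u|/|x|^2\le(|p|+|\kappa|)/|x|^2$. Since $\kappa=\Phi e^{|x|^2/2}$ and $|\kappa|\le 2|x|$, the integral of $|\kappa|$ with respect to $|x|$ is bounded, and (iv) follows.
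\end{proof}

We will often use the following remark. At a vertex $y\ne0$ the three unit tangents are at $120\dg$ to each other, so one of the edges leaves $y$ strictly inward. Hence, wherever Lemma \ref{lem:arc} applies,
\begin{equation}\label{eq:nomin}
\text{$|x|$ has no local minimum on $\Sigma$.}
\end{equation}

\section{A Penalized Problem}\label{sec:penal}

We use three \emph{large} cells, labelled $A,B,C$, and nine \emph{small} cells, labelled $1,\dots,9$. Cells are allowed to be empty. Fix a large number $\Lambda$, and set
\[
\rho_1=1,\quad\rho_2=\Lambda,\quad\rho_3=\Lambda+1,\quad\rho_j=\Lambda^{j-2}\ \ (4\le j\le8),\quad\rho_9=0.475\,\Lambda^7 .
\]
For $T\gg1$ put $m_j=e^{-\rho_j^2T^2/2}$ and $m_A=m_B=m_C=1$, and define the convex $C^{1,1}$ function
\[
G(v):=100\sum_{i\in\{A,B,C\}}\Big(v_i-\frac13\Big)^2+\sum_{j=1}^9\Big(200\,v_j+\frac{0.45\,\rho_jT}{m_j}\,(m_j-v_j)_+^2\Big).
\]
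By compactness and lower semi-continuity, $F(\Omega):=P(\Omega)+G(\gamma(\Omega))$ has a minimizer among all $12$-clusters. Any such minimizer is a minimizing cluster for its own measure.

\begin{theorem}\label{thm:penal}
If $\Lambda$ is large enough, then for all large $T$ every minimizer of $F$ has a disconnected cell.
\end{theorem}

We argue by contradiction. \emph{Until the end of the proof, $\Omega=\Omega^T$ is a minimizer of $F$ all of whose non-empty cells are connected, and $T\to\infty$ along a sequence.} We pass to subsequences freely. The symbol $o(\cdot)$ refers to $T\to\infty$, and a quantity is \emph{negligible} if it is $O(e^{-cT^2})$ for some $c>0$. The constants in $O(1/\Lambda)$ are absolute. Other constants may depend on $\Lambda$ unless stated otherwise.

The first variation of $F$ shows that \eqref{eq:EL} holds with $p_i=-\partial_iG(\gamma(\Omega))$. So the large cells have $|p_i|\le200$, and the small cells have
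\begin{equation}\label{eq:pressure}
p_j=0.9\,\rho_jT\,\big(1-\gamma(\Omega_j)/m_j\big)_+-200 .
\end{equation}
We may assume that $p_i/T\to\pi_i$. Then $\pi_A=\pi_B=\pi_C=0$ and $0\le\pi_j\le0.9\rho_j$. Moreover, any cluster $\Omega'$, with $h=\gamma(\Omega')-\gamma(\Omega)$, satisfies
\begin{equation}\label{eq:min}
P(\Omega')-P(\Omega)\ge\sum_ip_ih_i-CT\sum_i\frac{h_i^2}{m_i}.
\end{equation}

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item For large $T$, the small cell $\Omega_j$ lies in $\{|x|\ge\rho_jT-2\}$.
\item The large cells converge in $L^1(\gamma)$ to a tripod, that is, to three $120\dg$ sectors with a common apex. Their interface measures converge weakly.
\end{enumerate}
\end{lemma}
\begin{proof}
Merge $\Omega_j$ with the cell with which it has the largest interface. This lowers $P$ by at least $P(\Omega_j)/11$ and raises $G$ by at most $CT\gamma(\Omega_j)$. Alternatively, merge $\Omega_j\cup\dots\cup\Omega_9$ with the remaining cell with which this union has the largest interface. This also lowers $P$ by at least $P(\Omega_j)/11$. It raises $G$ by at most $CTm_j$, because the terms $200\,v_i$ compensate for any increase in the penalty of a large cell. Hence
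\begin{equation}\label{eq:elim}
P(\Omega_j)\le CT\min\{\gamma(\Omega_j),m_j\}.
\end{equation}
Comparison with the centered tripod gives $F(\Omega)<1$, so the large cells have measures within $1/10$ of $1/3$. The Gaussian isoperimetric inequality now gives $\gamma(\Omega_j)\le CTm_j$.

Suppose that $x\in\Omega_j$ and $|x|<\rho_jT-2$. On $B(x,1)$ we have $\varphi\ge cm_je^{T}$. So the Euclidean area of $\Omega_j$ and the length of $\partial\Omega_j$ in this disc are both $O(Te^{-T})$. Some circle about $x$ of radius less than $T^{-2}$ then misses $\Omega_j$, and by connectedness $\Omega_j\subset B(x,T^{-2})$. The Euclidean isoperimetric inequality gives $P(\Omega_j)\ge cT^2\gamma(\Omega_j)$, contrary to \eqref{eq:elim}. This proves (i).

By lower semi-continuity, an $L^1$ limit of the large cells minimizes $P+100\sum(v_i-1/3)^2$ among $3$-clusters, and the perimeters converge. The limit has three cells of positive measure. By the Gaussian double-bubble theorem \cite[Theorems 1.1 and 1.2]{MN}, such a minimizing cluster is a tripod. Convergence of the total perimeter, together with lower semi-continuity on open sets, gives the weak convergence.
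\end{proof}

By \eqref{eq:pressure} and part (i), Lemma \ref{lem:arc} and \eqref{eq:nomin} apply to all of $\Sigma$ outside a fixed disc. In particular, an edge which reaches radius $r$ outside that disc has
\begin{equation}\label{eq:fluxbound}
|\Phi|\le2re^{-r^2/2}.
\end{equation}

\section{The Limiting Diagram}\label{sec:diagram}

\subsection{The innermost region}

\begin{lemma}\label{lem:start}
For large $T$, the network in $\{T/8\le|x|\le T/4\}$ consists of three arcs. After rescaling by $1/T$ they converge to radial segments at mutual angles $120\dg$.
\end{lemma}
\begin{proof}
Fix a large $R$. By Lemma \ref{lem:local}(ii), the coarea formula and Fubini's theorem, there is $R_T\in[R,R+1]$ such that the circle $|x|=R_T$ crosses $\Sigma$ at exactly three points, within $o(1)$ of the rays of the tripod. By Lemmas \ref{lem:finite} and \ref{lem:arc}(iv), the polar angle has total variation $O(1/R)$ on the network in $\{R_T\le|x|\le T/2\}$. So each component of this network contains at most one of the three points, and by \eqref{eq:nomin} exactly one.

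There is no cycle, as it would enclose an entire large cell. By Lemma \ref{lem:flux}, each flux is therefore a signed sum of fluxes of edges reaching radius $T/2$. By \eqref{eq:fluxbound}, all curvatures in $\{R_T\le|x|\le T/4\}$ are negligible. Then \eqref{eq:EL} gives $|\inr{x}{\n}|\le401$ there, which for large $R$ excludes vertices and tops. The limiting directions are within $O(1/R)$ of those of the tripod, and $R$ is arbitrary.
\end{proof}

\subsection{Walls and sectors}

We may assume that the number of vertices and tops in $\{|x|\ge T/8\}$ is constant, and that after rescaling by $1/T$ each of them converges or tends to infinity. A radius is \emph{critical} if it is the norm of one of the limit points, or one of $\rho_1,\dots,\rho_9$.

Between two consecutive critical radii, the rescaled network consists of a fixed number of arcs which cross each circle once. Their curvature is negligible by \eqref{eq:fluxbound}, so they converge in $C^1$ to straight segments. We call these \emph{walls}; a priori, several walls may coincide. We write $(a|b)$ for a wall across which the label changes from $a$ to $b$ in the counterclockwise direction. By \eqref{eq:EL}, its polar angle at radius $\rho$ is
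\begin{equation}\label{eq:wall}
\theta(\rho)=\omega-\arcsin\frac{\pi_a-\pi_b}{\rho},
\end{equation}
where the constant $\omega$ is the \emph{direction} of the wall.

The region between consecutive walls $(a|w)$ and $(w|b)$, with directions $\omega$ and $\omega'$, is a \emph{sector} of the cell $w$. Its angular width is
\begin{equation}\label{eq:width}
(\omega'-\omega)+\arcsin\frac{\pi_a-\pi_w}{\rho}+\arcsin\frac{\pi_b-\pi_w}{\rho}\ \ge0 .
\end{equation}
The derivative of the width in $\rho$ has the sign of $2\pi_w-\pi_a-\pi_b$. Hence the walls of a sector of positive width, if continued, meet if and only if $\omega'<\omega$. Walls cannot cross, so they can meet at an angle only at a critical radius.

\subsection{The cost of a wall}

For a wall $e=(a|b)$ with $|\pi_a-\pi_b|\le\rho/2$, define its \emph{cost} by
\[
c_e(\rho):=\frac{\pi_a+\pi_b}{2}+\frac{\sqrt3}{2}\sqrt{\rho^2-(\pi_a-\pi_b)^2}.
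\]
In this range the cost is strictly increasing in each of $\rho$, $\pi_a$ and $\pi_b$. In particular
\begin{equation}\label{eq:costlower}
c_e(\rho)\ge\hs\rho,\quad\text{with equality only if }\pi_a=\pi_b=0 .
\end{equation}

\begin{lemma}\label{lem:satellite}
Suppose that a wall $e=(a|b)$, with $j\notin\{a,b\}$ and $|\pi_a-\pi_b|<\rho_j/2$, is present and disjoint from the other walls at all radii slightly above $\rho_j$. Then $\pi_j\le c_e(\rho_j)$.
\end{lemma}
\begin{proof}
Let $\rho$ be slightly above $\rho_j$, and let $y$ be the point of norm $\rho T$ on the corresponding edge. Let $W$ be the intersection of $B(y,1)$ with the $120\dg$ sector which has apex $y$ and is bisected by the outward tangent of the edge. Reassign $W$ to the cell $j$.

At scale $1/|y|$ about $y$, the edge converges to a line and the density to an exponential. Put $\sin\alpha=(\pi_a-\pi_b)/\rho$ and $\alpha_\pm=\alpha\pm60\dg$. Up to factors $1+o(1)$, the perimeter increases by
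\[
\frac{\varphi(y)}{|y|}\,(\sec\alpha_++\sec\alpha_--\sec\alpha),
\]
while the cells $a$ and $b$ lose the measures
\[
\mu_a=\frac{\varphi(y)}{|y|^2}(\tan\alpha-\tan\alpha_-),\qquad\mu_b=\frac{\varphi(y)}{|y|^2}(\tan\alpha_+-\tan\alpha).
\]
The circular part of $\partial W$ has relative weight $O(e^{-cT})$. We have $c_e(\rho)-\pi_b=\rho\sin\alpha_+$ and $c_e(\rho)-\pi_a=-\rho\sin\alpha_-$, and
\[
\sin\alpha_+(\tan\alpha_+-\tan\alpha)-\sin\alpha_-(\tan\alpha-\tan\alpha_-)=\sec\alpha_++\sec\alpha_--\sec\alpha .
\]
So the increase in perimeter equals $T\sum_{i\in\{a,b\}}(c_e(\rho)-\pi_i+o(1))\mu_i$. By \eqref{eq:min} it is at least $T\sum_{i\in\{a,b\}}(\pi_j-\pi_i-o(1))\mu_i$, because $\mu_i/m_j$ is negligible. Thus $\pi_j\le c_e(\rho)$, and we let $\rho\downarrow\rho_j$.
\end{proof}

\section{Births and Closures}\label{sec:events}

Fix a critical radius $\rho$ and a small $\eta>0$, and consider $\Sigma$ in the annulus $\big||x|-\rho T\big|\le\eta T$. By Lemma \ref{lem:arc}(iii), its components have diameter $O(\eta)T$. They therefore group around finitely many points $Tz$ with $|z|=\rho$. Let $\Gamma_z$ be the part near $Tz$. Its vertices and tops lie within $o(T)$ of $Tz$.

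The leaves of $\Gamma_z$ on the inner circle correspond to the walls \emph{arriving} at $z$, and those on the outer circle to the walls \emph{leaving} $z$. We record three facts.
\begin{itemize}
\item By \eqref{eq:nomin}, every component of $\Gamma_z$ has an inner leaf.
\item By \eqref{eq:fluxbound}, the edges with an outer leaf have negligible curvature within $o(T)$ of $Tz$.
\item A cycle in $\Gamma_z$ encloses an entire cell, since the cells are connected.
\end{itemize}

\subsection{One arriving wall}

\begin{lemma}\label{lem:one}
Suppose that exactly one wall $e=(a|b)$ arrives at $z$, with direction $\omega$, and that $\Gamma_z$ has a vertex.
\begin{enumerate}[(i)]
\item If $\Gamma_z$ has no cycle, then it has exactly one vertex, and its three edges have negligible curvature near that vertex. The leaving walls are $(a|w)$ and $(w|b)$ for some label $w$, with directions $\omega-60\dg$ and $\omega+60\dg$, and $\pi_w=c_e(\rho)$.
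\item Suppose that $\Gamma_z$ has a cycle, that only one cell $j$ is enclosed by its cycles, and that $\pi_i\le\hs\rho$ for all other cells $i$ adjacent to $\Gamma_z$. Then $\pi_j\ge(\hs+c_0)\rho$, where $c_0>0$ is absolute.
\end{enumerate}
\end{lemma}
In case (i) we say that $w$ is \emph{born} on $e$.

\begin{proof}
Removing an edge which lies on no cycle cuts off a part of $\Gamma_z$ having only outer leaves. By Lemma \ref{lem:flux}, every such edge has negligible curvature near $Tz$.

Let $y$ be a vertex of least norm. An edge leaving $y$ inward must descend to the inner leaf. So exactly one edge does, and the other two, $E_1$ and $E_2$, go outward and bound a third cell $w$. The arriving edge thus makes an angle of at most $30\dg$ with the radius, which means that $|\pi_a-\pi_b|\le\rho/2$. The outer normals of $\Omega_w$ at $y$ sum to $-\sqrt3$ times the outward tangent of the arriving edge. Adding \eqref{eq:EL} for $E_1$ and $E_2$ gives
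\begin{equation}\label{eq:birth}
\pi_w=c_e(\rho)+\lim\frac{\kappa_{E_1}(y)+\kappa_{E_2}(y)}{2T}.
\end{equation}

\emph{Claim.} Let $r_1=(\rho+o(1))T$, and suppose that $|\kappa|\le|x|/200$ on $E_1$ and $E_2$ below radius $r_1$. Then below $r_1$ these edges make angles of at least $50\dg$ with the radius, on opposite sides, and $y$ is the only vertex.

Indeed, by Lemma \ref{lem:arc}(ii) both angles are at most $67\dg$. At $y$ they add up to $120\dg$, so each is at least $53\dg$ there. Along each edge, $\inr{x}{\n}$ changes by at most $|x|/100$, which gives the bound $50\dg$. In particular $E_1$ and $E_2$ move apart. Suppose that the next lowest vertex $y'$ lies below $r_1$. Any edge leaving $y'$ inward descends to $y$, so there is exactly one, say $E_1$. But $E_1$ reaches $y'$ at an angle of at least $50\dg$ with the radius. One of the other two edges then makes an angle of at least $110\dg$ with the outward radius, so it also goes inward. This contradiction proves the claim.

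In case (i) all curvatures are negligible, and the claim and \eqref{eq:birth} give the result.

In case (ii) the only cycle is $\partial\Omega_j$. It has at least two vertices, so by the claim $E_1$ and $E_2$ lie on it, and $w=j$. By Lemma \ref{lem:flux} there is a single $\Phi$ such that $\kappa=\Phi e^{|x|^2/2}$ along the whole cycle, up to a negligible error. At a point of the cycle of largest norm, one of the outer normals of $\Omega_j$ satisfies $\inr{x}{\n}\ge\hs|x|$. There \eqref{eq:EL} gives $\kappa\ge-o(T)$. Hence $\kappa\ge-o(T)$ on the whole cycle.

Let $k=\lim\kappa(y)/(\rho T)\ge0$. By \eqref{eq:birth} and \eqref{eq:costlower}, it suffices to bound $k$ from below, and we may assume $k<1/300$. By the claim, the curvature exceeds $\rho T/300$ somewhere. Define $r_1>|y|$ by $\Phi e^{r_1^2/2}=\rho T/300$. Then
\[
\rho T\,(r_1-|y|)\to\log\frac1{300k}\in(0,\infty].
\]
By the claim, $E_1$ and $E_2$ reach the circle $|x|=r_1$ at points at least $r_1-|y|$ apart. The rest of the cycle joins these points and lies in $\{|x|\ge r_1\}$. Since $\kappa\le2|x|$, it also lies in $\{|x|\le r_1+7/(\rho T)\}$. By Lemma \ref{lem:arc}(iii), its length is at most $70N/(\rho T)$. Therefore $\log\frac1{300k}\le70N$.
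\end{proof}

\begin{lemma}\label{lem:once}
The cell $j$ is not born at two different points of the circle of radius $\rho_j$.
\end{lemma}
\begin{proof}
Suppose that it is, with vertices $y_1,y_2$. For $l=1,2$, let $\tau_l$ be the outward unit tangent of the arriving edge at $y_l$. Put $X_l=\chi(x-y_l)\tau_l$, where $\chi$ is a fixed cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

In $B(y_l,2)$ the network consists of three arcs of negligible curvature. Up to negligible errors in $C^1$, the normal component of $X_l$ is $0$ on the arriving arc and $-\hs\chi$ on the two arcs bounding $\Omega_j$. On those two arcs, $\chi$ varies only where $\varphi\le e^{-cT}\varphi(y_l)$. By (R3),
\[
Q(X_l)\le-c\,\varphi(y_l)/T .
\]
The first variations of the measures under $X_l$ are $O(\varphi(y_l)/T)$, and cells $i>j$ are not affected.

Choose $(s_1,s_2)\ne0$ so that $X=s_1X_1+s_2X_2$ preserves $\gamma(\Omega_j)$ to first order. Applying \eqref{eq:min} along the flow of $X$, with $m_0:=1$, gives
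\[
s_1^2Q(X_1)+s_2^2Q(X_2)\ge-C\,\frac{s_1^2\varphi(y_1)^2+s_2^2\varphi(y_2)^2}{m_{j-1}} .
\]
This is impossible, since $\varphi(y_l)/m_{j-1}$ is negligible.
\end{proof}

\subsection{Two arriving walls}

Suppose that exactly two walls $(a|s)$ and $(s|b)$ arrive at $z$, with $a\neq b$. The labels just beyond $z$ form a sequence $a,w_1,\dots,w_m,b$. The sectors $w_l$ start with zero width, so their widths are non-decreasing. By \eqref{eq:width},
\begin{equation}\label{eq:concave}
\text{the sequence }\ \pi_a,\pi_{w_1},\dots,\pi_{w_m},\pi_b\ \text{ is concave.}
\end{equation}
If $m=0$, a single wall $(a|b)$ leaves $z$, and \eqref{eq:wall} determines its direction. We then say that the sector $s$ \emph{closes}.

\section{Proof of the Main Results}\label{sec:proof}

\subsection{The greedy diagram}\label{subsec:greedy}

We first study a diagram defined by explicit rules. It starts from three radial walls at $120\dg$. At radius $\rho_j$, the cell $j$ is born on one wall $e$, and $\pi_j=c_e(\rho_j)$. For $j\le3$ this wall separates two large cells, and for $j\ge4$ it is a wall of least cost. Whenever two walls meet, the sector between them closes.

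For $j\le3$ we get $\pi_j=\hs\rho_j$. For $j\ge4$, all earlier pressures are $O(1/\Lambda)\rho_j$, so $\pi_j=(\hs+O(1/\Lambda))\rho_j$. The costs of the walls are then ordered first by their larger label and next by their smaller one, with the large cells counted as $0$.

\medskip
\noindent\textbf{Cells 1, 2, 3.} They occupy the three radial walls. After a rotation, cell $1$ spans the directions from $-60\dg$ to $60\dg$. Let $k$ be the cell from $60\dg$ to $180\dg$ and $l$ the cell from $180\dg$ to $300\dg$, so that $\{k,l\}=\{2,3\}$. The large cells become strips, and we may name them so that $A,B,C$ have directions $60\dg,180\dg,300\dg$.

\medskip
In each of the remaining steps, exactly one of the two sectors next to the newborn cell $j$ has width $O(1/\Lambda)$. That sector closes at a radius $(1+O(1/\Lambda))\rho_j>\rho_j$. By \eqref{eq:wall}, the wall of $j$ which crosses it is then deflected towards the inside of $j$, by a positive angle $\delta_j=O(1/\Lambda)$.

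\medskip
\noindent\textbf{Cell 4.} It is born between cell $1$ and a large cell. After a reflection, this wall is $(1|A)$. The new walls are $(1|4)$, of direction $0\dg$, and $(4|A)$, of direction $120\dg$. The latter meets $(A|k)$ at a radius $\bar\rho$, and continues as $(4|k)$ with direction $120\dg-\delta_4$, where
\begin{equation}\label{eq:delta}
\delta_4=\arcsin\frac{\pi_4}{\bar\rho}-\arcsin\frac{\pi_4-\pi_k}{\bar\rho}=\big(2+O(1/\Lambda)\big)\frac{\pi_k}{\rho_4}=\big(1+O(1/\Lambda)\big)\frac{\sqrt3}{\Lambda}.
\end{equation}
We chose $\rho_2$ and $\rho_3$ close together so that this holds for both values of $k$.

\medskip
\noindent\textbf{Cells 5 to 9.} These steps are determined by the rules. The table lists them, together with the fourth.
\[
\begin{array}{c|c|c|l}
j&\text{born on}&\text{closes}&\text{walls of $j$ afterwards, with their directions}\\\hline
4&(1|A)&A&(1|4):0\dg,\qquad(4|k):120\dg-\delta_4\\
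5&(C|1)&C&(l|5):240\dg+\delta_5,\qquad(5|1):0\dg\\
6&\text{the wall between $B$ and $2$}&B&(k|6):120\dg+\delta',\qquad(6|l):240\dg-\delta''\\
7&(1|4)&1&(5|7):300\dg+\delta_7,\qquad(7|4):60\dg\\
8&(4|k)&k&(4|8):60\dg-\delta_4,\qquad(8|6):180\dg-\delta_4-\delta_8\\
9&(l|5)&l&(6|9):180\dg+\delta_5+\delta_9,\qquad(9|5):300\dg+\delta_5
\end{array}
\]
Here $\{\delta',\delta''\}=\{0,\delta_6\}$. Up to and including the seventh step, every sector other than the one listed as closing has $\omega'\ge\omega$. So no other walls meet.

The eighth step is different: the walls $(7|4)$ and $(4|8)$ converge at the small angle $\delta_4$. By \eqref{eq:width} and \eqref{eq:delta} they meet at a point $z_*$, of polar angle $60\dg+O(1/\Lambda)$ and norm
\[
\rho_*=\big(1+O(1/\Lambda)\big)\frac{\pi_8}{\delta_4}=\big(1+O(1/\Lambda)\big)\frac{\Lambda^7}{2}.
\]
Thus $\rho_9=(0.95+O(1/\Lambda))\rho_*$. For large $\Lambda$,
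\begin{equation}\label{eq:pi9}
1.04\,\rho_9<\rho_*,\qquad0.82\,\rho_*\le\pi_9\le0.83\,\rho_*,\qquad\pi_i=O(1/\Lambda)\rho_*\ \ (i\ne9).
\end{equation}
Cell $9$ is born at polar angle about $240\dg$, opposite to $z_*$. Once $l$ has closed, the cyclic order of the sectors is $7,4,8,6,9,5$. The sectors $7$ and $8$ have width at least $120\dg-O(1/\Lambda)$. By \eqref{eq:width}, the sectors $5$ and $6$ have width at least $\pi_9/\rho-O(1/\Lambda)$, which is positive for $\rho\le\rho_+:=\sqrt\Lambda\,\rho_9$.

\subsection{The limiting diagram is greedy}

\begin{proposition}\label{prop:greedy}
For large $\Lambda$, the limiting diagram of $\Omega^T$ at radii below $\rho_*$ is the greedy diagram.
\end{proposition}
\begin{proof}
This holds initially by Lemma \ref{lem:start}. Let $\rho<\rho_*$ be critical, and assume that the diagram is greedy below $\rho$. Then at most two walls arrive at any point $z$, and two arrive only at the closures listed in the table. The large cells, and the cells $i$ with $\rho_i<\rho$, occupy sectors below $\rho$. So they are not enclosed by a cycle of any $\Gamma_z$. The cells with $\rho_i>\rho$ are absent by Lemma \ref{lem:local}. Hence a cycle can occur only if $\rho=\rho_j$, and then it encloses just the cell $j$.

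\medskip
\emph{No cell $i$ with $\rho_i<\rho$ is born at radius $\rho$.} Such a birth, on a wall $e$, would give $\pi_i=c_e(\rho)\ge\hs\rho$. For $i\le3$ this contradicts $\pi_i=\hs\rho_i$. For $i\ge4$ it forces $\rho<1.04\rho_i$, as $\pi_i\le0.9\rho_i$. In that range, every wall not adjacent to $i$ was already present at $\rho_i$. So $\pi_i\le c_e(\rho_i)<c_e(\rho)$, again a contradiction.

\medskip
\emph{Closures.} Suppose that two walls arrive at $z$. By the table, one of the two outer labels is the latest cell $j\ge4$, and $\pi_j>2\pi_i$ for every other label $i$ present. By \eqref{eq:concave}, no new sector can be adjacent to $j$. So $m=0$.

\medskip
\emph{Births.} Let $\rho=\rho_j$, so that all walls arrive at distinct points. At least two of them have both pressures $O(1/\Lambda)\rho_j$, and hence cost $(\hs+O(1/\Lambda))\rho_j$.

Suppose that $j$ is not born. Then either $j$ is enclosed by a cycle in one $\Gamma_z$, or it is absent from the annulus. In both cases all walls, except possibly one, continue unchanged. Lemma \ref{lem:satellite} gives
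\[
\pi_j\le\big(\hs+O(1/\Lambda)\big)\rho_j .
\]
In the first case this contradicts Lemma \ref{lem:one}(ii). In the second case $\Omega_j\subset\{|x|\ge(\rho_j+\eta)T\}$, so $\gamma(\Omega_j)/m_j\to0$. Then $\pi_j=0.9\rho_j$ by \eqref{eq:pressure}, which is also a contradiction.

So $j$ is born, and by Lemma \ref{lem:once} on exactly one wall $e$. All other walls continue unchanged. By Lemma \ref{lem:satellite}, $c_e(\rho_j)=\pi_j\le c_{e'}(\rho_j)$ for every other wall $e'$ to which that lemma applies. For $j\ge4$ it applies to all walls, so $e$ has least cost. For $j\le3$, a wall between two large cells arrives at radius $\rho_j$, and \eqref{eq:costlower} shows that $e$ must be such a wall.
\end{proof}

\subsection{The last event}

The walls $(7|4)$ and $(4|8)$ arrive at $z_*$, and $\Gamma_{z_*}$ has no cycle. We apply \eqref{eq:concave}. No new sector can be adjacent to a sector of cell $9$. If $9$ does not appear, then no new sector can be adjacent to $8$. So the labels just beyond $z_*$ are either $7,9,8$ or $7,8$. We exclude both.

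\begin{lemma}\label{lem:case1}
The labels beyond $z_*$ are not $7,9,8$.
\end{lemma}
\begin{proof}
Suppose that they are. We show that $\Omega_9$ is disconnected.

The cyclic order is now $7,9,8,6,9,5$. By \eqref{eq:wall} and \eqref{eq:pi9}, the new sector of cell $9$ expands, and its walls have directions in $(0\dg,120\dg)$. So no walls meet at radii in $(\rho_*,\rho_+]$. As in the proof of Proposition \ref{prop:greedy}, there are no cycles or births there either. At radius $\rho_+$, the sector $7$ contains all polar angles in $[305\dg,355\dg]$, and the sector $8$ contains all those in $[125\dg,175\dg]$.

By Lemma \ref{lem:arc}(iv), the polar angle has total variation $O(\Lambda^{-1/2})$ on the whole network in $\{|x|\ge\rho_+T\}$, with an absolute constant. Hence each of $\Omega_7$ and $\Omega_8$ contains a radial half-line starting at radius $\rho_+T$, in the corresponding range of angles. Continue these half-lines inward, inside the sectors $7$ and $8$, to the disc of radius $(\rho_9-1)T$, and join them inside that disc. By Lemma \ref{lem:local}(i), the resulting properly embedded line misses $\Omega_9$. It separates the two sectors of cell $9$.
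\end{proof}

\begin{lemma}\label{lem:case2}
The labels beyond $z_*$ are not $7,8$.
\end{lemma}
\begin{proof}
Suppose that they are. Then $\Gamma_{z_*}$ has three leaves and no cycle, so it has a single vertex $y$, with $|y|=(\rho_*+o(1))T$. The leaving edge has negligible curvature. By \eqref{eq:EL} and \eqref{eq:pi9}, it makes an angle $O(1/\Lambda)$ with the radius. The two arriving edges therefore reach $y$ at angles $\pm60\dg+O(1/\Lambda)$.

Let $(s,t)$ be the coordinates of $|y|(x-y)$, with the $s$-axis in the direction of $y$. For bounded $(s,t)$ we have $\varphi(x)=(1+o(1))\varphi(y)e^{-s}$. On an arriving edge, $\inr{x}{\n}=\Phi e^{|x|^2/2}+O(1/\Lambda)|y|$. Its angle $\psi$ with the $s$-axis thus satisfies
\[
\sin\psi=\pm\hs e^{s}+O(1/\Lambda)\qquad(s\le0).
\]
Integrate $dt/ds=\tan\psi$. On any fixed bounded range of $s$, the two edges are $C^1$-close, for $\Lambda$ and then $T$ large, to the curves
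\begin{equation}\label{eq:reaper}
t=\pm\Big(\frac\pi3-\arcsin\big(\hs e^s\big)\Big),\qquad s\le0 .
\end{equation}
As $s\to-\infty$, these approach two parallel lines at distance $2\pi/3$.

Consider the $120\dg$ sector which has its apex on the lower curve at $s=-L$ and is bisected by the positive $s$-direction. With the weight $e^{-(s+L)}$, its boundary has length $4$ and its area is $2\sqrt3$. As $L\to\infty$, the weighted length of the curves \eqref{eq:reaper} inside it tends to
\[
1+e^{-2\pi/(3\sqrt3)}>1.298 .
\]
Fix an absolute $L$ for which this length exceeds $1.295$. Now place the apex on the actual lower edge, at $s=-L$. If $\Lambda$ and $T$ are large, the actual edges have weighted length more than $1.29$ inside the sector.

Return to the original scale. Let $W$ be the part of the sector within distance $1$ of its apex, and reassign $W$ to cell $9$. The perimeter increases by at most
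\[
\Big(\frac{4-1.29}{2\sqrt3}+o(1)\Big)|y|\,\gamma(W)\le0.79\,\rho_*T\,\gamma(W).
\]
The set $W$ meets only the cells $4$, $7$ and $8$, and $\gamma(W)/m_9$ is negligible because $\rho_*>\rho_9$. So by \eqref{eq:min} and \eqref{eq:pi9}, the perimeter increases by at least
\[
\big(0.82-O(1/\Lambda)-o(1)\big)\rho_*T\,\gamma(W).
\]
For large $\Lambda$ these two bounds are incompatible.
\end{proof}

Lemmas \ref{lem:case1} and \ref{lem:case2} contradict the assumption made in Section \ref{sec:penal}. This proves Theorem \ref{thm:penal}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\Lambda$ and $T$ as in Theorem \ref{thm:penal}. Let $v$ consist of the non-zero measures of the cells of a minimizer of $F$. Every minimizing cluster of measure $v$, completed by empty cells, also minimizes $F$. It therefore has a disconnected cell.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
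A minimizing cluster is stationary, regular and stable \cite[Sections 4--5]{MN}. It is shown in \cite[Section 8.4]{MN}, with no restriction on $q$, that a stationary regular flat cluster with a disconnected cell is unstable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:concave}]
Take $q$ and $v$ as in the proof of Theorem \ref{thm:main}, and a minimizer whose last cell, say, is disconnected. Put
\[
g(s):=I_{q+1}(v_1,\dots,v_{q-1},v_q-s,s),\qquad0\le s\le v_q .
\]
Merging the last two cells shows that $g\ge I_q(v)$. Giving a new label to one component of the disconnected cell does not change the perimeter. So $g=I_q(v)$ at an interior point, and if $g$ were concave it would be constant.

On the other hand, merge the cell of measure $s$ with the neighbor with which it has the largest interface. This gives
\[
g(s)\ge I_q(v')+\tfrac1q\,I_2(s,1-s)
\]
for some $v'$ with $|v'-v|\le2s$. Since $v$ minimizes $I_q+G$ and $G$ is Lipschitz, we have $I_q(v')\ge I_q(v)-Cs$. By the Gaussian isoperimetric inequality, $I_2(s,1-s)/s\to\infty$ as $s\to0$. So $g(s)>I_q(v)$ for small $s>0$, and $g$ is not concave.
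\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

\subsection{How many cells are needed?}

By \cite{MN}, planar minimizers with at most three cells have connected cells. We have not tried to optimize the number $12$, and the first $q$ for which connectedness fails remains unknown. Our proof is by contradiction, so it does not identify the disconnected cell, although it suggests that this is cell $9$.

\subsection{Other dimensions and Euclidean space}

We used $n=2$ to bound the complexity of the network and to integrate the equation of an edge. We do not prove an analogue for $n\ge3$.

Heppes' Euclidean conjecture also remains open. The example suggests looking in high dimension. There the perimeter of a bubble is proportional to $v^{1-1/n}$, so splitting is almost free, as it is far out in Gaussian space. Two large bubbles which meet nearly tangentially could play the role of the walls $(7|4)$ and $(4|8)$. We do not know how to force such a contact in a global minimizer.

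\end{document}
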